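\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singular continuous spectrum at positive Lyapunov exponent]
{Purely singular continuous spectrum at positive Lyapunov exponent and Diophantine frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

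\begin{abstract}
Fix any Diophantine frequency. We prove that, in H\"older classes up to the Lipschitz threshold, a generic quasi-periodic Schr\"odinger operator with uniformly positive Lyapunov exponent has purely singular continuous spectrum for a.e.\ phase, and a zero-dimensional density of states. As an application, every analytic potential with uniformly positive exponent, including that of the supercritical almost Mathieu operator, has Gevrey perturbations, small in $C^{2-\epsilon}$, for which the exponent stays uniformly positive while localization and absolute continuity of the density of states both fail.
\end{abstract}

\maketitle

\section{Introduction}

For a real continuous function $v$ on $\T=\R/\Z$ and a phase $\theta\in\T$, consider
\begin{equation}
(H_{v,\theta}\psi)(j):=\psi(j+1)+\psi(j-1)+v(\theta+j\alpha)\psi(j)
\end{equation}
on $\ell^2(\Z)$. The frequency $\alpha$ is fixed throughout and is Diophantine:
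\begin{equation}\label{eq_dc}
\norm{j\alpha}_{\T}\ge c_0\abs{j}^{-\tau}\quad(j\ne0)
\end{equation}
for some $c_0>0$ and $\tau\ge1$. Let $\mu_{v,\theta}$ be the spectral measure of $\delta_0$ and $\ud n_v=\int\ud\mu_{v,\theta}\,\ud\theta$ the density of states. The Lyapunov exponent (LE) satisfies Thouless' formula \cite{CFKS},
\begin{equation}\label{eq_thouless}
L_v(z)=\int\log\abs{\lambda-z}\,\ud n_v(\lambda),\qquad z\in\mathbb{C}.
\end{equation}
We put $\Gamma(v):=\inf_{E\in\R}L_v(E)$.

If $\Gamma(v)>0$, the measures $\mu_{v,\theta}$ are a.s.\ singular by the Ishii--Pastur theorem. They are also mutually singular for a.e.\ pair of phases. This is a theorem of Deift and Simon \cite{DS}, which Marx \cite{M} extended to Jacobi matrices and applied to extended Harper's model. Neither theorem says whether the measures have atoms.

The classical ways to lose the atoms use an exceptional parameter: a Liouville frequency \cite{AS}, or a phase from a null set \cite{JS}. For Diophantine $\alpha$ and a.e.\ $\theta$, positivity of the LE has been expected to give localization for rather general $v$; see \cite[Remark 3]{J} and its discussion in \cite{GJ}. For analytic $v$, Bourgain and Goldstein \cite{BG} proved localization after removing a null set of frequencies. Ge and Jitomirskaya \cite{GJ} have now proved it for every Diophantine frequency, along with absolute continuity of $\ud n_v$. Outside the analytic class there are localization theorems for monotone potentials (see \cite{JLS}) and, at large coupling, for $C^2$ cosine-type potentials \cite{Si,FSW,FV} and transversal Gevrey potentials \cite{E1}.

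Our main result is that below Lipschitz regularity the generic behavior is the opposite one: there are no eigenvalues at all. For $0<\beta\le1$ let $C^{\beta-}:=\bigcap_{0<\beta'<\beta}C^{\beta'}(\T,\R)$, a Fr\'echet space. For $\gamma>0$ let $\mathcal P_{\beta,\gamma}$ be the closure in $C^{\beta-}$ of $\{v\in C^{\beta-}:\Gamma(v)>\gamma\}$. As $L_v(E)$ is upper semicontinuous in $v$, every $v\in\mathcal P_{\beta,\gamma}$ has $L_v(E)\ge\gamma$ at all energies.

\begin{theorem}\label{thm_main}
Let $\alpha$ be Diophantine, $0<\beta\le1$ and $\gamma>0$. For all $v$ in a dense $G_\delta$ subset of $\mathcal P_{\beta,\gamma}$:
\begin{enumerate}
\item[(i)] $H_{v,\theta}$ has purely singular continuous spectrum for a.e.\ $\theta$;
\item[(ii)] $\ud n_v$ is carried by a set of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

For example, $\Gamma(2\lambda\cos2\pi x)\ge\log\lambda$ by Herman's bound. So for any $\lambda>1$, and $\alpha$ the golden mean, all eigenvalues of the almost Mathieu operator can be removed, for a.e.\ phase, by an arbitrarily small perturbation in $C^{1-}$ that keeps the LE uniformly positive. The resulting spectral measures are continuous, live on one zero-dimensional set, and are mutually singular for a.e.\ pair of phases by \cite{DS,M}.

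The construction behind Theorem \ref{thm_main} produces smooth potentials at each step, which gives the following application. Recall that $v$ is in the Gevrey class $G^s$ if $\norm{v^{(m)}}_\infty\le C^{m+1}m!^s$ for some $C$ and all $m$.

\begin{theorem}\label{thm_smooth}
For every Diophantine $\alpha$ there is $s<\infty$ with the following property. Let $v$ be real analytic with $\Gamma(v)>\gamma>0$, and let $0<\beta<1$ and $\epsilon>0$. There is $\tilde v\in G^s$ with $\norm{\tilde v-v}_{C^{1+\beta}}<\epsilon$ and $\Gamma(\tilde v)>\gamma$ such that:
\begin{enumerate}
\item[(i)] $H_{\tilde v,\theta}$ has non-empty singular continuous spectrum for a.e.\ $\theta$;
\item[(ii)] $\ud n_{\tilde v}$ gives positive weight to a set of Hausdorff dimension zero.
\end{enumerate}
If $v$ is a Morse function, so is $\tilde v$, with the same number of critical points.
\end{theorem}

\begin{remark}
Thus both conclusions of \cite{GJ} quoted above fail even for Gevrey potentials with exactly two critical points, both non-degenerate. This is compatible with \cite{FV,E1}, where the required coupling depends on the sampling function. We do not claim that the spectrum in Theorem \ref{thm_smooth} is purely continuous, and we have not optimized $s$. We do not decide whether (i) of Theorem \ref{thm_main} can hold for a Lipschitz $v$ with $\Gamma(v)>0$.
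\end{remark}

The closest predecessor of Theorem \ref{thm_main} is the theorem of Boshernitzan and Damanik \cite{BD}: for $\alpha$ with unbounded partial quotients, a generic continuous $v$ gives no eigenvalues for a.e.\ phase. Their proof uses Gordon's lemma, which does not reach the golden mean, and gives no uniform lower bound on the LE. Such a bound is fragile. Wang and You \cite{WY} showed that positivity of the LE is not open even in $C^\infty$; see also \cite{XZ}.

Our mechanism does not use almost repetitions of the whole potential. We make some finite-volume eigenvalues exactly independent of the phase on small intervals. An orbit that visits such an interval twice then carries two states of equal energy. We tune the potential so that these states mix, and so that the two resulting eigenvalues are again independent of the phase. Iterating spreads each state over infinitely many centers. Meanwhile we shift unrelated parts of the orbit by independent random constants, which keeps the density of states diffuse enough for \eqref{eq_thouless} to remain positive.

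Several ingredients have precedents. The category argument follows Simon \cite{S}. Prescribing eigenvalues and solving for the potential goes back to Craig \cite{Cr} and P\"oschel \cite{P}. An infinite sequence of mixing resonances appears in Eliasson's work on compact skew products \cite{E2}. Small shifts of the potential are used to control the LE by Avila \cite{A}, and random bumps at many scales to separate eigenvalues by Chulaevsky \cite{Ch}.

Sec.~\ref{sec_main} contains the inductive construction (Propositions \ref{prop_step} and \ref{prop_limit}) and the proof of Theorem \ref{thm_main}. In Sec.~\ref{sec_app} we start the same induction from a single eigenvalue at the top of the spectrum and obtain Theorem \ref{thm_smooth}.

\section{Proof of the Main Theorem}\label{sec_main}

Constants $C,c>0$ may change from line to line. Through Proposition \ref{prop_limit} they depend only on $\alpha$. Restrictions to intervals of $\Z$ always have Dirichlet boundary conditions.

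By \eqref{eq_dc} and the Erd\H os--Tur\'an inequality there is $\vartheta=\vartheta(\alpha)\in(0,1)$ such that orbit segments of length $t$ have discrepancy at most $Ct^{-\vartheta}$, and such that the first return time $t(x)$ to any half-open interval $I$ of small length $h$ obeys
\begin{equation}\label{eq_return}
h^{-\vartheta}\le t(x)\le h^{-1/\vartheta},\qquad x\in I.
\end{equation}
The interval $I$ splits into at most three subintervals, its \emph{components}, on which $t$ is constant. We call $(x+j\alpha)_{0\le j<t(x)}$ the \emph{block} with \emph{base} $x$, and write $J(x)$ for the restriction of $H_{v,x}$ to $[0,t(x)-1]$. The map $(x,j)\mapsto x+j\alpha$ is a measure preserving bijection onto $\T$. Hence a potential can be modified independently at each site of each block. Every orbit is a concatenation of blocks, and so is every block of a smaller interval $I'\subset I$.

Let $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$, and $S'(x)=c\exp(-\frac1x-\frac1{1-x})$ in between. Then $S\in G^2$, and $S|_{(0,1)}$ has a bounded holomorphic extension to $(0,1)+i(-1,1)$. For $0<\kappa'<\kappa$ we use the partition of unity
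\begin{equation}\label{eq_chi}
\chi_j(x):=S\Big(\frac{x-j\kappa}{\kappa'}\Big)-S\Big(\frac{x-(j+1)\kappa}{\kappa'}\Big).
\end{equation}
The intervals $[j\kappa,j\kappa+\kappa']$ are its \emph{transition zones}. The \emph{cutoff} of an interval $[x_1,x_2]$ with margin $\kappa'$ is $S(\frac{x-x_1}{\kappa'})S(\frac{x_2-x}{\kappa'})$.

Positivity of the LE will be tracked as follows. For $0<r\le\frac12$, call a real symmetric $t\times t$ matrix $J$ \emph{$(r,\nu,\gamma)$-tame} if, for every $E\in\R$, it has at most $\nu t$ eigenvalues in $[E-r,E+r]$ and $\log\abs{\det(J-E-ir)}\ge\gamma t$. This property is preserved by direct sums.

\begin{lemma}\label{lem_tame}
Let $J$ be $(r,\nu,\gamma)$-tame, with eigenvalues $\lambda_j$.
\begin{enumerate}
\item[(i)] For $0<r'\le r$ and $E\in\R$,
\[
\sum_j\log\max\{\abs{\lambda_j-E},r'\}\ge\log\abs{\det(J-E-ir)}-C\nu t\log(1/r').
\]
\item[(ii)] Let $X,Y$ be real symmetric, with $\operatorname{rank}X\le2\nu t$, $\norm Y\le r$ and $1+\norm J+\norm X\le K$. Then $J+X+Y$ is $(r,C\nu,\gamma-C\nu\log(K/r)-\norm Y/r)$-tame.
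\end{enumerate}
\end{lemma}

\begin{proof}
(i) Replacing $\abs{\lambda_j-E-ir}$ by the maximum lowers its logarithm by at most $\log(2r/r')$ if $\abs{\lambda_j-E}\le r$, and by at most $m^{-2}$ if $\abs{\lambda_j-E}\ge mr$, $m\ge1$. Now sum over $j$.

(ii) Adding $X$ changes the number of eigenvalues in any interval by at most $\operatorname{rank}X$. Adding $Y$ moves each eigenvalue by at most $\norm Y$. The function $\log\abs{\lambda-E-ir}$ is $1/r$-Lipschitz and has variation at most $C\log(K/r)$ on $[-K,K]$.
\end{proof}

Determinants control the boundary values of eigenvectors. If $\psi$ is a normalized eigenvector of a restriction to $[0,t-1]$, with eigenvalue $E$, and $J_1$ is the restriction to the first $m<t$ sites, the three-term recurrence gives
\begin{equation}\label{eq_end}
\abs{\psi(0)}=\frac{\abs{\psi(m)}}{\abs{\det(J_1-E)}}\le\frac1{\abs{\det(J_1-E)}}.
\end{equation}
The same holds at the other end.

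We need two facts about holomorphic maps. The first transfers estimates from a real point to a complex disc.

\begin{lemma}\label{lem_freeze}
Let $f$ be holomorphic with $\abs f\le e^\Lambda$ on $\abs z<4$, where $\Lambda\ge1$, and let $0<\delta<\frac12$. For all $x\in[-1,1]$ outside a set of measure $C\Lambda\delta^2$,
\[
\abs{f(z)-f(x)}\le\delta\big(\abs{f(x)}+e^{-\Lambda}\big)\quad\text{whenever }\abs{z-x}\le c\delta^3/\Lambda.
\]
\end{lemma}

\begin{proof}
If $\abs f\le e^{-\Lambda}$ on $\abs z\le2$, use Cauchy's estimate. Otherwise Jensen's formula shows that $f$ has at most $C\Lambda$ zeros in $\abs z<3$. Divide by their Blaschke product for that disc. The quotient $g$ has no zeros, is bounded by $e^\Lambda$, and exceeds $e^{-\Lambda}$ in modulus somewhere in $\abs z\le2$. Harnack's inequality gives $\abs{g'/g}\le C\Lambda$ on $\abs z\le2$. Discard those $x$ within $\delta^2$ of a zero. For the others, $\abs{f'/f}\le C\Lambda\delta^{-2}$ on $\abs{z-x}\le\delta^2/2$.
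\end{proof}

\begin{lemma}\label{lem_fix}
If $\Phi$ is holomorphic on the ball $\norm y_\infty<\varrho$ of $\mathbb C^m$ and $\norm\Phi_\infty\le\varrho/10$, then $y=\Phi(y)$ has a unique solution. It depends holomorphically on holomorphic parameters, and it is real if $\Phi$ preserves real vectors.
\end{lemma}

\begin{proof}
By Cauchy's estimate along complex lines, $\Phi$ is a $\frac15$-contraction of the closed ball of radius $\varrho/2$. Iterate it, starting from $0$.
\end{proof}

We can now state the inductive hypothesis.

\begin{definition}
A \emph{stage} with parameters $(T,M,D,r,\nu,\gamma,p)$ consists of a real $v\in G^2$, an interval $I$, finitely many disjoint subintervals of $I$ called \emph{cells}, and for each cell a finite, possibly empty, set of reals called its \emph{marked levels}. We require:
\begin{enumerate}
\item[(S1)] $1/\nu\le M\le t(x)\le T$ on $I$. Each cell lies in a component and has length at least $1/T$.
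\item[(S2)] $\abs v,\abs{v'}\le T$. There is a non-empty set $X\subset\T$ of at most $T$ points such that, near each $x\notin X$, $v$ extends holomorphically to $\abs{z-x}<\frac12\dist(x,X)$ with bound $T$.
\item[(S3)] $J(x)$ is $(r,\nu,\gamma)$-tame for every $x\in I$.
\item[(S4)] For \emph{every} $x$ in a cell, each marked level of that cell is an eigenvalue of $J(x)$. Its normalized real eigenvector $\varphi$ is called a \emph{marked vector}, and:
\begin{enumerate}
\item[(a)] the level is at distance at least $e^{-D}$ from the rest of the spectrum of $J(x)$;
\item[(b)] $\abs\varphi\le e^{-D^2}$ at both end sites of the block, and $\norm\varphi_\infty\le p$;
\item[(c)] the matrix $(\varphi(j)^2)$, with rows indexed by the marked vectors and columns by the sites, has a real right inverse of $\ell^\infty$ operator norm at most $T$.
\end{enumerate}
\end{enumerate}
\end{definition}

Given a stage, let $\Pi_\theta$ be the orthogonal projection in $\ell^2(\Z)$ onto the span of the marked vectors of all blocks along the orbit of $\theta$. For a covariant family $X_\theta$ set $\norm X_2^2:=\int\norm{X_\theta\delta_0}^2\ud\theta$. If $X_\theta$ acts block by block through matrices $X(x)$, then
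\begin{equation}\label{eq_hs}
\norm X_2^2=\int_I\norm{X(x)}_{\mathrm{HS}}^2\,\ud x.
\end{equation}

\begin{prop}\label{prop_step}
There are $C_0\ge3$ and $C_1$, depending only on $\alpha$, with the following property. Let $\gamma_*>0$ and let $T$ be large in terms of $\alpha$ and $\gamma_*$. Suppose a stage and a number $P$ satisfy
\[
(\log T)^2\le P\le D\le T,\qquad\eta:=e^{-P}\le r^2,\qquad\gamma':=\gamma-C_1\nu P\ge\gamma_*.
\]
Then there is a stage with potential $v_+$, interval $I'\subset I$, projections $\Pi'$ and parameters $(T',M',D',r',\nu',\gamma',p')$, where
\[
T'=T^{C_0},\quad M',D'\in[T,T'],\quad r'=\eta^4,\quad\nu'=3/M,\quad p'=0.9p+1/T.
\]
Moreover $v_+=v+g+w$, where $g$ is constant along each block of $I$, $0\le g\le\eta$, $\abs w\le e^{-D^2/3}$, and
\begin{equation}\label{eq_increment}
\norm{(v_+-v)^{(m)}}_\infty\le\eta\,T'^{\,m+1}m!^2\quad(m\ge0),\qquad\norm{\Pi'-\Pi}_2\le T^{-3}.
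\end{equation}
\end{prop}

\begin{proof}
A quantity is \emph{polynomial} if it lies between $T^{-C}$ and $T^C$. Note that $\eta$ is smaller than any such quantity. Blocks of $I$ are called old and blocks of $I'$ new.

\step{Step 1: Scales.}
Let $Q=T^C$ with $C\ge9$ large. Dirichlet's theorem and \eqref{eq_dc} give an integer $q$ and a polynomial $d$ with
\[
q\alpha\equiv d\pmod1,\qquad0<d\le T^{-9},\qquad2T<\abs q\le Q.
\]
Put $D'=Q^2$, $\ell=\lceil D'^3\rceil$ and $M'=\ell T^8$. By \eqref{eq_return}, and since $\abs I\ge1/T$, there is $I'\subset I$ whose return times lie in $[M',N]$ with $N$ polynomial. Choose a polynomial integer $j_0$ such that $\kappa:=d/j_0$ satisfies
\begin{equation}\label{eq_sep}
5\kappa<\min_{1\le j\le N}\norm{j\alpha}_\T.
\end{equation}
In particular $j_0>5$. Let $\kappa'=\kappa T^{-8}$. The two \emph{end segments} of a new block are its shortest initial and final unions of old blocks of length at least $\ell$.

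\step{Step 2: Random shifts and pairs.}
Call $j$ and $j+j_0$ twins if $\lfloor j/j_0\rfloor$ is even. Let $\omega_j$ be uniformly distributed on $[0,\eta]$, equal for twins and otherwise independent. On $I$ set $g=\sum\omega_j\chi_j$, summing over those functions \eqref{eq_chi} whose support lies in the interior of a component. Extend $g$ to $\T$ by making it constant along old blocks. It is smooth, and $\abs{g'}\le1$. By \eqref{eq_sep}, each independent variable affects at most two of the old blocks in a given new block.

Two old blocks $B,B'$ of a new block are \emph{partners} if they avoid its end segments, their bases lie in the same cell and differ by $d$, and two twin functions $\chi_j$ from the sum equal $1$ at the respective bases. Partners start $\abs q>2T$ sites apart, so they are not adjacent. They receive the same shift $\omega$, which affects no other old block of this new block. A \emph{pair} consists of two partners and a marked level $E_0$ of their cell. It has two marked vectors $\varphi,\varphi'$ and the energy $E:=E_0+\omega$.

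An old block based in a cell has a unique partner unless its base is within $2d$ of an endpoint of the cell, or its base is in a transition zone, or the block is within $2\ell$ sites of an end of the new block. These three kinds of blocks fill subsets of $\T$ of measure at most $4dT^2$, $CT^{-7}$ and $C\ell/M'$. Thus the number of unpaired marked vectors in the new block over $x$ has integral at most $CT^{-7}$ over $I'$.

\step{Step 3: Tameness.}
Let $J$ be the restriction of $H_{v,\theta}$ to $t$ sites forming consecutive old blocks, plus any real diagonal matrix of norm at most $2\eta$. The bonds between the blocks have rank at most $2t/M\le2\nu t$. For suitable $C_1$, Lemma \ref{lem_tame} therefore gives
\begin{equation}\label{eq_concat}
\sum_j\log\max\{\abs{\lambda_j(J)-E},\eta^4\}\ge\gamma't\qquad(E\in\R).
\end{equation}

Next we claim that, with probability at least $1-T^C\eta$, the following holds for all $x\in I'$ and $E\in\R$: at most ten of the shifted old blocks in the new block over $x$ have an eigenvalue within $2r'$ of $E$.

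Indeed, $I'$ splits into $CN$ intervals on which the decomposition into old blocks is constant and their eigenvalues are $2T$-Lipschitz in $x$. It therefore suffices to test $T^Cr'^{-2}$ points $(x,E)$, with $4r'$ in place of $2r'$. Fix such a point and eleven old blocks. By \eqref{eq_sep}, at most four of them have their base within $2\kappa$ of an endpoint of a component. The shift of any other is a convex combination of at most two variables, so it has density at most $2/\eta$. It shares a variable with at most two other blocks. Hence three of the eleven have independent shifts with this density bound. The probability that all three have an eigenvalue within $4r'$ of $E$ is at most $(16Tr'/\eta)^3$. Summing over test points and triples gives $T^Cr'\eta^{-3}=T^C\eta$, as claimed.

On this event, for any real $w$ with $\abs w\le r'$, a new block of length $t$ for $v+g+w$ has at most $10T+2t/M\le3t/M$ eigenvalues in $[E-r',E+r']$. Together with \eqref{eq_concat}, this will give (S3).

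\step{Step 4: Non-resonance.}
Consider a pair, with $B$ to the left of $B'$. Let $i\in B$ and $i'\in B'$ be the first sites where $\abs\varphi$ and $\abs{\varphi'}$ are maximal, so that $\varphi(i)^2,\varphi'(i')^2\ge1/T$. Removing $i$ and $i'$ cuts the new block into a left, a middle and a right segment. Call the pair \emph{good} if, for the potential $v+g$, the resolvents at $E$ have norm at most $e^{5D}$ on these three segments and at most $\eta^{-2}$ on the two end segments.

We show that a pair is good with probability at least $1-CN\eta$. Condition on all variables except $\omega$. The end segments do not depend on $\omega$, while $E=E_0+\omega$, so their condition fails with probability at most $4N\eta$.

Let $J_B$ be the unshifted matrix of $B$. For $0<\abs{\lambda-E_0}<e^{-D}/(2T)$, (S4a) gives
\[
\abs{(J_B-\lambda)^{-1}(i,i)}\ge\frac1{T\abs{\lambda-E_0}}-2e^D>0.
\]
By Cramer's rule, $J_B$ with the site $i$ removed has no eigenvalue in this range, nor at $E_0$. Its resolvent at $E_0$ thus has norm at most $2Te^D$. The same holds for $B'$. In each of the three segments, take the Schur complement at energy $E$ that eliminates the sites in $B\cup B'$. The eliminated part does not depend on $\omega$. The complement is therefore $Z-\omega$, with $Z$ symmetric and independent of $\omega$. With probability at least $1-2N\eta$ its inverse has norm at most $\eta^{-2}$. In that case the resolvent of the segment has norm at most $CT^2e^{2D}\eta^{-2}\le e^{5D}$.

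By Markov's inequality we can now fix the $\omega_j$ so that the event of Step 3 occurs and
\begin{equation}\label{eq_lost}
\int_{I'}l(x)\,\ud x\le CT^{-7},
\end{equation}
where $l(x)$ counts the old marked vectors over $x$ that do not belong to a good pair.

\step{Step 5: The new cells.}
Put $\delta=N^{-10}$. Consider the points of $X$ and the endpoints of $I$, of $I'$, of the cells and of the transition zones. There are polynomially many $x$ for which some $x+j\alpha$, $0\le j\le N$, is one of these points. So we can cover $I'$, up to measure $\delta$, by disjoint subintervals of a polynomial radius $\rho_1$ whose centers are at distance at least $10\rho_1$ from all such $x$. On each of these intervals the decomposition into old blocks, the pairs and their energies are constant. The new block matrix $J(z)$ for $v+g$ is holomorphic on the concentric disc of radius $4\rho_1$, with entries bounded by $T+1$.

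Apply Lemma \ref{lem_freeze}, rescaled and with $\Lambda=N^3$, to all the functions
\[
f_\Sigma(z)=\det(J_\Sigma(z)-E),
\]
where $\Sigma$ is an interval of sites and $E$ is the energy of a pair. There are at most $N^3$ of them. We obtain a polynomial $\rho_2$ such that, for all $x_0\in I'$ outside an exceptional set of measure $C\delta$,
\begin{equation}\label{eq_frozen}
\abs{f_\Sigma(z)-f_\Sigma(x_0)}\le\delta\big(\abs{f_\Sigma(x_0)}+e^{-N^3}\big)\qquad(\abs{z-x_0}\le\rho_2).
\end{equation}

Divide the covering intervals into intervals $K$ of length between $\rho_2/8$ and $\rho_2/4$, and discard those that are entirely exceptional. In each remaining $K$ choose $x_0$ minimizing $l$ among the non-exceptional points. Let $\chi_K$ be the cutoff of $K$ with margin $\delta\abs K$. The new cells are the sets $\{\chi_K=1\}$. We now fix $K$ and keep only the pairs that are good at $x_0$, with $i,i',\varphi,\varphi'$ taken at $x_0$.

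\step{Step 6: Reduction to two sites.}
Put $\zeta=e^{-D^2}$. Each resolvent entry of a segment $\Sigma$ has the form $\pm f_{\Sigma_1}f_{\Sigma_2}/f_\Sigma$. All these determinants are bounded by $(3T)^N$, and $\abs{f_\Sigma(x_0)}\ge e^{-5DN}$ for the five segments of a good pair. So \eqref{eq_frozen} gives, for each such entry $G$,
\begin{equation}\label{eq_G}
G(z)=(1+O(\delta))G(x_0)+O(e^{-N^3/2})\qquad(\abs{z-x_0}\le\rho_2).
\end{equation}
In particular, on this disc the resolvents have norm at most $e^{6D}$ on the left, middle and right segments, and at most $2N\eta^{-2}$ on the end segments.

Add a complex diagonal matrix $w$, and let the energy $\lambda$ vary, with $\norm w_\infty$ and $\abs{\lambda-E}$ at most $e^{-7D}$. Write $\mathcal J=J(z)+w-\lambda$. There are unique vectors $u,u'$ with $\mathcal Ju=\mathcal Ju'=0$ away from $\{i,i'\}$, taking the values $(1,0)$ and $(0,1)$, respectively, at $(i,i')$. Define
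\begin{gather*}
a=(\mathcal Ju)(i),\qquad a'=(\mathcal Ju')(i'),\qquad b=(\mathcal Ju)(i')=(\mathcal Ju')(i),\\
m=\sum_ju(j)^2,\qquad m'=\sum_ju'(j)^2.
\end{gather*}
These are holomorphic and bounded by $e^{CD}$. The number $\lambda$ is an eigenvalue of $J(z)+w$ exactly when $aa'=b^2$. The eigenvector is then $cu+c'u'$, where $ac+bc'=0$. Since $a=u^{\top}\mathcal Ju$,
\begin{equation}\label{eq_hf}
\partial a/\partial w_j=u(j)^2,\qquad\partial a/\partial\lambda=-m.
\end{equation}
Here and below the same statements hold for the primed quantities.

Let $w=0$, $\lambda=E$ and $x\in K$, and let $\varphi_x$ be the old marked vector at $x$, extended by zero. By (S4b), $\norm{\mathcal J\varphi_x}\le2\zeta$. As $\varphi_x-\varphi_x(i)u$ vanishes at $i$ and $i'$, the resolvent bounds give
\begin{equation}\label{eq_phi}
\norm{\varphi_x-\varphi_x(i)u}\le e^{CD}\zeta.
\end{equation}
At $x_0$ it follows that $1\le m\le2T$ and $\abs a,\abs b\le e^{CD}\zeta$. Now $a$ is the determinant of all sites to the left of $i'$, divided by those of the left and middle segments. So \eqref{eq_frozen} extends the bound $\abs a\le e^{CD}\zeta$ to $\abs{z-x_0}\le\rho_2$.

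Let a subscript $0$ denote the value at $(z,w,\lambda)=(x_0,0,E)$. On the region
\begin{equation}\label{eq_region}
\abs{z-x_0}<\rho_2,\qquad\norm w_\infty,\ \abs{\lambda-E}\le\zeta^{1/3},
\end{equation}
we have
\begin{equation}\label{eq_stable}
m=m_0(1+O(\delta)),\qquad\norm{u/\sqrt m\mp\varphi}=O(\delta),\qquad b=b_0(1+O(\delta)).
\end{equation}
The first two statements follow from \eqref{eq_G}, \eqref{eq_phi} and Cauchy's estimate in $(w,\lambda)$. For the third, note that $\pm1/b$ is the determinant of $\mathcal J$ on the middle segment. Its dependence on $z$ is controlled by \eqref{eq_frozen}, and $(w,\lambda)$ changes it by a factor $1+O(Ne^{6D}\zeta^{1/3})$. Cauchy's estimate also bounds the first two derivatives of $a$, $m$ and $a/m$ in $(w,\lambda)$ by $e^{CD}$ on \eqref{eq_region}.

For each pair define the constant
\[
\sigma:=\tfrac54\abs{b_0}/\sqrt{m_0m_0'}.
\]
The middle segment has at most $2\abs q$ sites, so $\abs{b_0}\ge(3T)^{-2\abs q}$. Hence
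\begin{equation}\label{eq_sigma}
e^{-D'}\le\sigma\le e^{CD}\zeta.
\end{equation}

\step{Step 7: Tuning.}
We find $w(z)$ for which $E\pm\sigma$ are eigenvalues of $J(z)+w(z)$, simultaneously for all pairs and all $\abs{z-x_0}<\rho_2$.

Let $A(z,w)$ be the vector listing $a/m$ and $a'/m'$ at $\lambda=E$ for all pairs. Let $\mathsf A$ be the matrix with the corresponding rows $(\varphi(j)^2)_j$ and $(\varphi'(j)^2)_j$. Old blocks are disjoint, so (S4c) gives a right inverse $R$ of $\mathsf A$ with $\norm R_\infty\le T$. By Step 6, $\norm{A(z,0)}_\infty\le e^{CD}\zeta$. By \eqref{eq_hf} and \eqref{eq_stable}, $\norm{\partial_wA(z,0)-\mathsf A}_\infty=O(\delta)$.

Put $\varrho=\zeta^{1/2}$. For $\norm y_\infty<\varrho$ and $\norm{y_*}_\infty<\varrho/20$, Taylor's formula gives
\[
\norm{y_*+y-A(z,Ry)}_\infty\le\varrho/20+e^{CD}\zeta+CT\delta\varrho+e^{CD}\varrho^2\le\varrho/10.
\]
Lemma \ref{lem_fix} yields a holomorphic $W(z,y_*)=Ry$ with
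\[
A(z,W(z,y_*))=y_*,\qquad\norm W_\infty\le T\varrho\le\zeta^{1/3}.
\]

Take the entries of $y_*$ belonging to each pair to be $(\sigma\xi,\sigma\xi')$, where $(\xi,\xi')$ ranges over the unit polydisc centered at $(\frac35,-\frac35)$. This is permitted by \eqref{eq_sigma}. By \eqref{eq_hf} and \eqref{eq_stable}, at $\lambda=E\pm\sigma$ we have
\begin{equation}\label{eq_a}
a=\sigma m_0(\xi\mp1+O(\delta)),\qquad a'=\sigma m_0'(\xi'\mp1+O(\delta)).
\end{equation}
So the two equations $aa'=b^2$ become
\[
(\xi-1)(\xi'-1)=\tfrac{16}{25}+O(\delta),\qquad(\xi+1)(\xi'+1)=\tfrac{16}{25}+O(\delta).
\]
The errors are holomorphic in $z$ and in the unknowns of all pairs. Without the errors, $(\frac35,-\frac35)$ is a solution, and the Jacobian determinant there is $-\frac{12}5$. Apply the local inverse of the left-hand side for each pair, and then Lemma \ref{lem_fix}. We obtain a simultaneous solution $(\xi,\xi')=(\frac35,-\frac35)+O(\delta)$. This defines $w(z)$, which is holomorphic and real for real $z$.

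\step{Step 8: The new stage.}
On the new blocks over $x\in K$ add $\chi_K(x)w(x)$ to $v+g$, and add nothing elsewhere. This defines $v_+$. Mark the levels $E\pm\sigma$ on the cell in $K$.

Property (S3) follows from Step 3, since $\zeta^{1/3}\le\eta^4$. All margins and radii used are polynomial. Enlarge $X$ by the sites of the blocks based at the endpoints of the transition zones and margins. For $C_0$ large, Cauchy's estimate and $S\in G^2$ then give (S1), (S2) and the first bound in \eqref{eq_increment}.

Let $x$ lie in a new cell. With $i$ and $i'$ removed, the new matrix has no eigenvalue within $e^{-7D}$ of $E$. By interlacing, $E\pm\sigma$ are the only eigenvalues of the full matrix in that range. Together with \eqref{eq_sigma} this gives (S4a).

By \eqref{eq_a}, the ratio $\abs{c'\sqrt{m'}}/\abs{c\sqrt m}$ equals $\frac54\abs{\xi\mp1}+O(\delta)$, which is $\frac12+O(\delta)$ at $E+\sigma$ and $2+O(\delta)$ at $E-\sigma$. With suitable signs, the new marked vectors are therefore
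\begin{equation}\label{eq_mix}
\frac{2\varphi+\varphi'}{\sqrt5}+O(\delta),\qquad\frac{\varphi-2\varphi'}{\sqrt5}+O(\delta),
\end{equation}
with errors in $\ell^2$. Since $\varphi$ and $\varphi'$ have disjoint supports, these vectors have sup norm at most $p'$. The levels $E\pm\sigma$ are at distance at least $\eta^2/(2N)-2\zeta^{1/3}\ge\eta^4$ from the spectra of the tuned end segments. So \eqref{eq_end} and \eqref{eq_concat} bound their end values by $e^{-\gamma_*\ell}\le e^{-D'^2}$. This is (S4b).

By \eqref{eq_mix}, the new matrix of squares is $\mathsf B\mathsf A+O(\delta)$ in $\ell^\infty$ operator norm, where $\mathsf B$ is a direct sum of copies of $\frac15\left(\begin{smallmatrix}4&1\\1&4\end{smallmatrix}\right)$. As $\norm{\mathsf B^{-1}}_\infty=\frac53$, a Neumann series gives a right inverse of norm at most $2T$. This is (S4c).

Finally, $\varphi_x=\pm\varphi+O(\delta)$ on $K$, by \eqref{eq_phi} and \eqref{eq_stable}. Hence \eqref{eq_mix} gives
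\[
\norm{\Pi'(x)-\Pi(x)}_{\mathrm{HS}}\le\sqrt{l(x_0)}+CN\delta
\]
on the cell. The part of $I'$ that is exceptional or outside the cells has measure at most $C\delta$, and there the squared norm is at most $N$. By \eqref{eq_hs}, \eqref{eq_lost} and the choice of $x_0$, we get $\norm{\Pi'-\Pi}_2^2\le CT^{-7}$.
\end{proof}

Iteration turns almost all of the marked vectors into continuous spectrum.

\begin{prop}\label{prop_limit}
There are $s$ and $C_2$, depending only on $\alpha$, with the following property. Let $\gamma_*>0$. Consider a stage with potential $v_0$ and projections $\Pi^0$, where $T_0$ is large in terms of $\alpha,\gamma_*$ and
\begin{equation}\label{eq_initial}
D_0=(\log T_0)^2,\quad r_0\ge T_0^{-1},\quad\nu_0=(\log T_0)^{-3},\quad\gamma_0\ge\gamma_*+\frac{C_2}{\log T_0}.
\end{equation}
Then there are $\tilde v\in G^s$ and a covariant family of orthogonal projections $\Pi_\theta$ with
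\[
\norm{\tilde v-v_0}_{C^2}\le e^{-D_0/2},\qquad\Gamma(\tilde v)\ge\gamma_*,\qquad\norm{\Pi-\Pi^0}_2\le2T_0^{-3}.
\]
For a.e.\ $\theta$, the range of $\Pi_\theta$ lies in the continuous subspace of $H_{\tilde v,\theta}$, and in its spectral subspace for a fixed set $\mathcal E$ of Hausdorff dimension zero.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop_step} repeatedly, with $P_k=(\log T_k)^2$ for $k=0,1$ and $P_k=T_{k-2}^{1/2}$ for $k\ge2$. For large $T_0$ we have $(\log T_k)^2\le P_k\le D_k$ and $P_{k+1}\ge8P_k$, so $\eta_k\le r_k^2$ for all $k$. Also $\nu_1\le3\nu_0$, and $\nu_k\le3/T_{k-2}$ for $k\ge2$. Thus $C_1\sum\nu_kP_k\le C_2/\log T_0$, and $\gamma_k\ge\gamma_*$ throughout. Clearly $p_k\to0$.

For $k\ge2$ we have $\eta_k=\exp(-T_{k+1}^{a})$ with $a=1/(2C_0^3)$. Summing \eqref{eq_increment} shows that $v_k$ converges to some $\tilde v\in G^{2+1/a}$, with the stated $C^2$ bound and with $\norm{\tilde v-v_k}_\infty\le2\eta_k$. Apply \eqref{eq_concat} to restrictions of $H_{\tilde v,\theta}$ to longer and longer unions of blocks of stage $k$. This gives $L_{\tilde v}(E+i\eta_k^4)\ge\gamma_*$ for all $E$. Letting $k\to\infty$ in \eqref{eq_thouless}, we get $\Gamma(\tilde v)\ge\gamma_*$.

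By \eqref{eq_increment} and covariance, for a.e.\ $\theta$ the projections $\Pi_\theta^k$ converge strongly to a projection $\Pi_\theta$, and $\norm{\Pi-\Pi^0}_2\le2T_0^{-3}$. Fix such a $\theta$, a normalized eigenvector $\psi$ of $H=H_{\tilde v,\theta}$, and a site $j$. Let $B$ be the block of stage $k$ containing $j$. All later shifts $g$ are constant on $B$. So on $B$ we have $\tilde v=v_k+g_B+O(e^{-D_k^2/3})$ for a constant $g_B$. Each marked vector $\varphi$ of $B$, with level $E_\varphi$, therefore obeys
\[
\norm{(H-E_\varphi-g_B)\varphi}\le Ce^{-D_k^2/3}.
\]
The levels are $e^{-D_k}$-separated. Hence $\abs{\langle\varphi,\psi\rangle}\le Ce^{D_k-D_k^2/3}$ for all these $\varphi$ with at most one exception, and
\[
\abs{(\Pi_\theta^k\psi)(j)}\le CT_ke^{D_k-D_k^2/3}+\sup\{\abs{\langle f,\psi\rangle}:\norm f\le1,\ \norm f_\infty\le p_k\}.
\]
Both terms tend to zero. Thus $\Pi_\theta\psi=0$.

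Stage $k$ has at most $T_k^2$ marked levels. Let $\mathcal E_k$ be their $\sqrt{\eta_k}$-neighborhood. Then $\mathcal E=\limsup\mathcal E_k$ has Hausdorff dimension zero. Since $\norm{(H-E_\varphi)\varphi}\le C\eta_k$, we have $\norm{\mathbf 1_{\R\setminus\mathcal E_k}(H)\Pi_\theta^k\delta_j}\le CT_k\sqrt{\eta_k}\to0$. So the range of $\Pi_\theta$ lies in the spectral subspace of $\bigcup_{k\ge m}\mathcal E_k$ for every $m$, hence in that of $\mathcal E$.
\end{proof}

It remains to find an initial stage near a given potential. From now on constants may also depend on that potential and on the H\"older exponents. Set
\[
\Omega_v(r):=\sup_{E\in\R}\int\frac{r^2}{(\lambda-E)^2+r^2}\,\ud n_v(\lambda).
\]

\begin{lemma}\label{lem_volume}
Let $v$ be H\"older of exponent $\beta\in(0,1]$, with seminorm $[v]_\beta$. Let $J$ be the restriction of any $H_{v,\theta}$ to $t$ consecutive sites, and put $\epsilon_t=C(1+[v]_\beta)t^{-\beta\vartheta}$. For $E\in\R$ and $r>0$, the matrix $J$ has at most $2t(\Omega_v(r)+\epsilon_t/r)$ eigenvalues in $[E-r,E+r]$, and
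\[
\big|t^{-1}\log\abs{\det(J-E-ir)}-L_v(E+ir)\big|\le\epsilon_t/r.
\]
\end{lemma}

\begin{proof}
Let $z=E+iy$. By the resolvent identity, $\theta\mapsto(H_{v,\theta}-z)^{-1}(0,0)$ has H\"older seminorm at most $[v]_\beta y^{-2}$, and its Birkhoff sum differs from $\tr(J-z)^{-1}$ by at most $Cy^{-2}$. The discrepancy bound gives
\[
\Big|t^{-1}\tr(J-z)^{-1}-\int(\lambda-z)^{-1}\ud n_v\Big|\le\epsilon_ty^{-2}.
\]
Take imaginary parts. Setting $y=r$ gives the first claim, and integrating over $y\ge r$ gives the second.
\end{proof}

Theorem \ref{thm_main} assumes nothing about the regularity of $\ud n_v$. A small, rapidly oscillating perturbation supplies what we need.

\begin{lemma}\label{lem_smooth}
Let $0<\beta_0<\beta_1<1$, $v\in C^{\beta_1}$ and $a=(\beta_1-\beta_0)/4$. Let $q\to\infty$ through integers with $\norm{q\alpha}_\T\le1/q$, and put
\[
\bar v(x)=v(x)+q^{2a-\beta_1}\cos2\pi qx,\qquad r=q^{a-\beta_1}.
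\]
Then $\bar v\to v$ in $C^{\beta_0}$, $\Omega_{\bar v}(r)\le Cq^{-a/2}$, and $\inf_EL_{\bar v}(E+ir)\ge\Gamma(v)-o(1)$.
\end{lemma}

\begin{proof}
The perturbation has $C^{\beta_0}$ norm $O(q^{-2a})$. Put $t=\lceil q^a\rceil$. If $\theta$ and $\theta'$ lie in the same interval $[m/q,(m+1)/q)$ and $0\le j<t$, then
\[
\bar v(\theta+j\alpha)=v(\theta'+j\alpha)+q^ar\cos2\pi q\theta+O(q^{-\beta_1}).
\]
For either potential, the phase average of the normalized eigenvalue counting function on $t$ sites differs from the integrated density of states by at most $2/t$. Average over $\theta$ and $\theta'$ independently in each interval. For any function $f$ we get
\begin{align*}
\int f\,\ud n_{\bar v}={}&\int_0^1\!\!\int f(\lambda+q^ar\cos2\pi y)\,\ud n_v(\lambda)\,\ud y\\
&+O\big(t^{-1}\operatorname{Var}f+q^{-\beta_1}\operatorname{Lip}f\big),
\end{align*}
where the variation is taken over a fixed interval containing the spectra. For $f=\log\abs{\lambda-E-ir}$, the main term is at least $\Gamma(v)$ and the error is $O(q^{-a}\log q)$. For $f=r^2/((\lambda-E)^2+r^2)$, the $y$-integral is $O(q^{-a/2})$ uniformly in $\lambda$, and the error is $O(q^{-a})$.
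\end{proof}

We measure the point spectrum by
\[
F(v):=\int_\T\sum_E\mu_{v,\theta}(\{E\})^2\,\ud\theta\in[0,1].
\]
With $k_m(x)=\max\{0,1-m\abs x\}$ we have
\begin{equation}\label{eq_F}
F(v)=\inf_m\int_\T\iint k_m(E-E')\,\ud\mu_{v,\theta}(E)\,\ud\mu_{v,\theta}(E')\,\ud\theta.
\end{equation}
Thus $F$ is upper semicontinuous in the uniform norm. The next statement lowers it by a definite amount.

\begin{prop}\label{prop_drop}
Let $0<\beta_0<\beta_1<1$, let $v\in C^{\beta_1}$ have $\Gamma(v)>\gamma>0$, and let $\epsilon>0$. There is $\tilde v\in G^s$ with $\norm{\tilde v-v}_{C^{\beta_0}}<\epsilon$, $\Gamma(\tilde v)>\gamma$ and
\begin{equation}\label{eq_drop}
F(\tilde v)\le F(v)-F(v)^5/256+\epsilon.
\end{equation}
Moreover, there are finitely many open intervals $\Delta$ with $\sum\abs\Delta^\epsilon<\epsilon$ whose union has $\ud n_{\tilde v}$-measure greater than $1-\epsilon$.
\end{prop}

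\begin{proof}
Fix $\gamma<\gamma_*<\gamma_0<\Gamma(v)$, and take $\bar v$, $q$, $r$ from Lemma \ref{lem_smooth}. All limits are as $q\to\infty$. Let $I=[0,h)$ with $h=q^{-C}$, and put $M=h^{-\vartheta}$, $N=\lceil h^{-1/\vartheta}\rceil$ and $\ell=\lceil\sqrt M\rceil$. If $C$ is large, Lemmas \ref{lem_volume}, \ref{lem_smooth} and \ref{lem_tame}(ii) show the following. For any potential within $r^2$ of $\bar v$ in the uniform norm,
\begin{equation}\label{eq_tame0}
\text{all restrictions of length at least $\ell$ are $(r,q^{-c},\gamma_0)$-tame.}
\end{equation}

\step{A staircase.}
Let $\rho=N^{-C'}$ for a large fixed integer $C'$. Replace $\bar v$ by $\sum_j\bar v(j\rho)\chi_j$, using \eqref{eq_chi} with $\kappa=\rho$ and $\kappa'=\rho N^{-3}$. The change is $O(N\rho^{\beta_1})$ in the uniform norm and $O(N^4)$ in $C^{\beta_1}$. By interpolation it is $O(N^4\rho^{\beta_1-\beta_0})=o(1)$ in $C^{\beta_0}$.

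The bases whose blocks meet a transition zone have measure at most $N^{-3}$. The rest of $I$ consists of $O(1/\rho)$ intervals $K$ on which the block matrix is constant. Discard those shorter than $\rho N^{-3}$.

We use Minami's estimate \cite{Mi,CGK}: if independent variables, uniform on $[0,b]$, are added to the diagonal of a fixed $t\times t$ Jacobi matrix, the probability of two eigenvalues in a given interval $\Delta$ is at most $(\pi t\abs\Delta/b)^2$. With $b=\rho^2$, the probability that some two eigenvalues are closer than $\rho^5$ is thus $O(N^2\rho)<1$. For each $K$ choose a diagonal perturbation that avoids this event, multiply it by the cutoff of $K$ with margin $\rho N^{-4}$, and add it. Call the resulting potential $v_0$. Then $v_0\to v$ in $C^{\beta_0}$, and \eqref{eq_tame0} applies to $v_0$. The cells are the sets where the cutoffs equal $1$. Their blocks cover $\T$ up to measure $O(N^{-2})$.

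Put $T_0=\rho^{-6}$, $r_0=r$ and $p_0=1$, and define $D_0,\nu_0$ by \eqref{eq_initial}. Then (S1)--(S3) and \eqref{eq_initial} hold. On a cell, call an eigenvalue $E_j$ and its normalized eigenvector $\psi_j$ \emph{regular} if $E_j$ is at distance at least $\rho^5/3$ from the spectra of the first and last $\ell$ sites. At most $2\ell$ eigenvalues are not regular. By \eqref{eq_tame0}, Lemma \ref{lem_tame}(i) and \eqref{eq_end}, regular vectors have end values at most $e^{-\gamma\ell}\le e^{-D_0^2}$. So they satisfy (S4a) and (S4b).

\step{The marked levels.}
Fix a cell with block length $t$, and put
\[
f=t^{-1}\sum_{j\text{ regular}}\norm{\psi_j}_4^4\in[1/(2N),1].
\]
Since $\norm{\psi_j}_4^4\le\norm{\psi_j}_\infty^2\le1$, at least $ft/2$ regular vectors have a site $i_j$ with $\psi_j(i_j)^2\ge f/2$. By orthonormality, a given site occurs as $i_j$ at most $2/f$ times. Hence $\sum_k\psi_j(i_k)^2\le2/f$ for each $j$.

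Select these vectors independently with probability $f^2/16$. Given that $j$ is selected, Markov's inequality shows that
\[
\sum_{k\ne j\text{ selected}}\psi_j(i_k)^2\le f/4
\]
with probability at least $\frac12$. So for some selection, at least $f^3t/64$ selected vectors obey this inequality. Mark those. On the marked indices the matrix $(\psi_j(i_k)^2)$ is diagonally dominant, and its inverse has $\ell^\infty$ norm at most $4/f\le T_0$. This gives (S4c). Also
\[
t^{-1}\sum_{j\text{ marked}}\norm{\psi_j}_4^4\ge f^5/256.
\]

For a phase $\theta$ whose block through the site $0$ is based in a cell, regard the $\psi_j$ of that block as elements of $\ell^2(\Z)$. For other $\theta$, the sums below are empty. Define
\[
F_0=\int\sum_{j\text{ regular}}\psi_j(0)^4\,\ud\theta,\qquad F_1=\int\sum_{j\text{ marked}}\psi_j(0)^4\,\ud\theta.
\]
Jensen's inequality gives $F_1\ge F_0^5/256$. For a.e.\ $\theta$, both ends of the block through $0$ recede to infinity as $h\to0$. Its spectral measure at $0$ therefore tends weakly to $\mu_{v,\theta}$. Testing against each $k_m$ in \eqref{eq_F} gives $F_0\le F(v)+o(1)$.

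\step{Conclusion.}
Let $\tilde v$ and $\Pi$ be given by Proposition \ref{prop_limit}, and write $H=H_{\tilde v,\theta}$. Let $\Delta_j$ be the open $e^{-D_0/4}$-neighborhood of a regular $E_j$. Within one block these intervals are disjoint. Since $\norm{(H-E_j)\psi_j}\le2e^{-D_0/2}$,
\begin{equation}\label{eq_window}
\norm{\psi_j-\mathbf 1_{\Delta_j}(H)\psi_j}\le2e^{-D_0/4}.
\end{equation}
The non-regular vectors have density at most $2\ell/M=o(1)$. Hence
\begin{equation}\label{eq_expand}
\delta_0=\sum_{j\text{ regular}}\psi_j(0)\psi_j+o(1)\quad\text{in }L^2(\T;\ell^2(\Z)).
\end{equation}
It follows that the intervals $\Delta_j$ of all cells together have $\ud n_{\tilde v}$-measure $1-o(1)$. There are at most $T_0^2$ of them, and $D_0=(\log T_0)^2$. This proves the last claim.

The marked terms of \eqref{eq_expand} sum to $\Pi_\theta^0\delta_0=\Pi_\theta\delta_0+o(1)$. Together with \eqref{eq_window} this gives
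\[
\delta_0=\Pi_\theta\delta_0+\sum_{j\text{ regular, unmarked}}\psi_j(0)\mathbf 1_{\Delta_j}(H)\psi_j+o(1).
\]
Apply the seminorm $\phi\mapsto(\sum_E\norm{\mathbf 1_{\{E\}}(H)\phi}^4)^{1/4}$, which is at most $\norm\phi$. It vanishes on $\Pi_\theta\delta_0$. As the $\Delta_j$ are disjoint, its fourth power on the sum is at most $\sum\psi_j(0)^4$, taken over the same indices. Integrating in $\theta$,
\[
F(\tilde v)\le F_0-F_1+o(1)\le F_0-F_0^5/256+o(1).
\]
Since $x-x^5/256$ is increasing on $[0,1]$, \eqref{eq_drop} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The space $\mathcal P=\mathcal P_{\beta,\gamma}$ is completely metrizable, and $\{\Gamma>\gamma\}$ is dense in it. For $\epsilon>0$, the set $\mathcal U_\epsilon=\{v\in\mathcal P:F(v)<\epsilon\}$ is open. It is also dense. Indeed, as long as $F\ge\epsilon$, Proposition \ref{prop_drop} lowers $F$ by at least $\epsilon^5/512$. It does so by a perturbation that is arbitrarily small in any given $C^{\beta_0}$, $\beta_0<\beta$, and that preserves $\Gamma>\gamma$. A bounded number of applications therefore reaches $\mathcal U_\epsilon$.

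Let $\mathcal V_\epsilon$ consist of those $v\in\mathcal P$ whose density of states has the last property stated in Proposition \ref{prop_drop}. This set is dense by that proposition, and open because $\ud n_v$ depends weakly continuously on $v$.

By Baire's theorem, $\bigcap_m(\mathcal U_{2^{-m}}\cap\mathcal V_{2^{-m}})$ is a dense $G_\delta$. Let $v$ belong to it. The limit superior of the corresponding unions of intervals has full $\ud n_v$-measure and Hausdorff dimension zero, which is (ii). Since $F(v)=0$, the measure $\mu_{v,\theta}$ has no atoms for a.e.\ $\theta$. By covariance the same is true of the spectral measures of all $\delta_j$, so $H_{v,\theta}$ has no eigenvalues. As $L_v\ge\gamma$, the Ishii--Pastur theorem \cite{CFKS} excludes absolutely continuous spectrum. This is (i).
\end{proof}

\section{An application: Smooth perturbations of analytic potentials}\label{sec_app}

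The staircase used above is not a $C^1$-small perturbation. For Theorem \ref{thm_smooth} it is enough to flatten one eigenvalue near a critical point, which costs much less. We use that, for analytic $v$ with $\Gamma(v)>0$ and Diophantine $\alpha$, the integrated density of states is H\"older continuous \cite{GS,HZ}. Thus $\Omega_v(r)\le Cr^c$.

\begin{proof}[Proof of Theorem \ref{thm_smooth}]
Fix $\gamma<\gamma_*<\gamma_0<\Gamma(v)$. For $h\to0$ put $M=h^{-\vartheta}$, $N=h^{-1/\vartheta}$, $\ell=\lceil\sqrt M\rceil$ and $r=\ell^{-\vartheta/2}$. By Lemmas \ref{lem_volume} and \ref{lem_tame}(ii), for any potential within $r^2$ of $v$, all restrictions of length at least $\ell$ are $(r,\ell^{-c},\gamma_0)$-tame. Let $E_*$ be the top of the spectrum of $H_{v,\theta}$, which does not depend on $\theta$. Every restriction of $H_{v,\theta}$ has spectrum in $(-\infty,E_*]$.

\step{A state near the top of the spectrum.}
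We claim that, for some $\theta$, the restriction to $[-\ell,\ell]$ has an eigenvalue above $E_*-N^{-10}$. Suppose not, and let $L_*=L_v(E_*+ir)>\gamma$. By Lemmas \ref{lem_volume} and \ref{lem_tame}(i), its determinant at $E_*$ has modulus at least $e^{(2\ell+1)(L_*-o(1))}$ for every $\theta$. Determinants of length $\ell$ have modulus at most $e^{\ell(L_*+o(1))}$. By Cramer's rule, the resolvent entries from $0$ to $\pm\ell$ are then at most $\frac14$. For any $\phi\in\ell^2(\Z)$ and any $j$ it follows that
\[
\abs{\phi(j)}\le\tfrac14\sum_\pm\abs{\phi(j\pm(\ell+1))}+N^{10}\sum_{\abs{k-j}\le\ell}\abs{((H_{v,\theta}-E_*)\phi)(k)}.
\]
Hence $\norm{(H_{v,\theta}-E_*)\phi}$ is at least a fixed positive multiple of $\norm\phi$, a contradiction.

Let $\psi$ be the normalized top eigenvector for such a $\theta$. It is positive by the Perron--Frobenius theorem, so the eigenvalue equation gives $\psi(j\pm1)\le C\psi(j)$. As $\Gamma(v)>0$, $v$ is non-constant and has finitely many critical points, say $m$. Fix open neighborhoods $U\Subset U'$ of the critical set, independent of $h$, so small that $U'$ never contains $m+1$ consecutive points of an orbit. Within $m$ sites of the maximum of $\psi$ there is then a site whose phase is outside $U'$. Translating this site to $0$, we have
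\[
\theta\notin U',\qquad\psi(0)^2\ge c/\ell,\qquad\operatorname{supp}\psi\subset[-2\ell,2\ell].
\]

Choose an interval $I$ of length $h$ that contains no $\theta+j\alpha$ with $\abs j\le3\ell$, and whose endpoints are farther than $2N^{-2}$ from all $\theta+j\alpha$ with $\abs j\le N$. The excluded positions have measure $O(\ell h+1/N)=o(1)$, so this is possible. The phase $\theta$ is the $i$-th site of a block with some base $x_*$, and it is at least $3\ell$ sites from both ends. The interval $K=[x_*-N^{-2},x_*+N^{-2}]$ lies in a component of $I$. We change the potential only at the $i$-th site of the blocks over $K$, hence outside $U$.

\step{Isolating the top eigenvalue.}
Add $N^{-6}\chi_K(x)$ at that site, where $\chi_K$ is the cutoff of $K$ with margin $N^{-2}/2$. This perturbation is $O(N^{-2})$ in $C^2$. Let $J(x)$ be the resulting matrix and $\lambda(x)$ its top eigenvalue. Testing with $\psi$ gives
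\[
\lambda(x_*)\ge E_*-N^{-10}+cN^{-6}/\ell\ge E_*+N^{-7}.
\]
On the other hand, $\lambda(x)\le E_*+N^{-6}\chi_K(x)$. So $\lambda$ attains its maximum $E_0\ge E_*+N^{-7}$ at a point $x_0$ whose distance from the ends of $K$ is at least $cN^{-3}$.

\step{Flattening it.}
Let $a(x)$ be the Schur complement of $J(x)-E_0$ at the site $i$:
\[
a(x)=J(x)_{ii}-E_0-G_-(x)-G_+(x).
\]
Here $G_\pm$ are the diagonal resolvent entries at $i\pm1$ of the two sides of the block. The spectra of the sides lie below $E_0-N^{-7}$. So $G_\pm$ are holomorphic and bounded by $2N^7$ within distance $N^{-8}$ of $K$, which gives $\abs{a''}\le CN^{23}$. Since $J(x)\le E_0$, we have $a\le0$ on $K$, and $a(x_0)=0$. Hence $a'(x_0)=0$.

Let $\rho=N^{-C'}$ with $C'$ large, and let $\chi$ be the cutoff of $[x_0-2\rho,x_0+2\rho]$ with margin $\rho$. Subtract $\chi a$ from the potential at the site $i$, and call the result $v_0$. This change is $O(N^{23}\rho)$ in $C^1$ and $O(N^{23})$ in $C^2$. It is therefore $O(N^{23}\rho^{1-\beta})=o(1)$ in $C^{1+\beta}$.

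Take $[x_0-\rho,x_0+\rho]$ as the only cell and $E_0$ as its only marked level. On the cell the Schur complement now vanishes identically, so $E_0$ is an eigenvalue. Put $T_0=\rho^{-2}$, $r_0=r$ and $p_0=1$, and define $D_0,\nu_0$ by \eqref{eq_initial}. Properties (S1)--(S3) hold, with $X$ consisting of the breakpoints of the two cutoffs and a fixed finite net adapted to the strip of analyticity of $v$.

Only one site of the block was changed. By interlacing, all other eigenvalues are at most $E_*$, which gives (S4a). The spectra of the first and last $\ell$ sites also lie in $(-\infty,E_*]$, so Lemma \ref{lem_tame}(i) and \eqref{eq_end} give (S4b). For (S4c), use the column vector with all entries equal to $1$.

\step{Conclusion.}
Proposition \ref{prop_limit} gives $\tilde v\in G^s$ with $\Gamma(\tilde v)\ge\gamma_*>\gamma$. By \eqref{eq_hs},
\[
\norm\Pi_2\ge\sqrt{2\rho}-2T_0^{-3}>0.
\]
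By ergodicity, $\Pi_\theta\ne0$ for a.e.\ $\theta$. So $H_{\tilde v,\theta}$ has a non-trivial continuous subspace, which is singular by the Ishii--Pastur theorem. This proves (i). The $\ud n_{\tilde v}$-measure of $\mathcal E$ is at least $\norm\Pi_2^2$, which proves (ii).

Finally, as $h\to0$ we have $\tilde v\to v$ in $C^{1+\beta}(\T)$ and in $C^2(U)$. If $v$ is Morse, each of its critical points therefore persists and stays non-degenerate, and no new ones appear.
\end{proof}

\end{document}
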